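\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{The backbones of supercritical super-Brownian motion and the entire solutions of the Fisher--KPP equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The backbone decompositions of a supercritical superprocess are driven by its multiplicative martingales. For super-Brownian motion, these correspond to the entire solutions of the Fisher--KPP equation in $\R^d$. We classify all such solutions, in every dimension. Apart from the constant $1$, they are in bijection with the finite measures on a closed ball, and the bijection is an explicit order-preserving homeomorphism. This proves a conjecture of Hamel and Nadirashvili \cite{HN2}. It also determines all bounded martingale functions of super-Brownian motion, and singles out among them the one behind the prolific backbone of Berestycki, Kyprianou and Murillo-Salas \cite{BKM}. The proof uses time inversion to turn the question into one about initial traces in a ball.
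\end{abstract}

\section{Introduction}

The backbone decomposition goes back to Evans and O'Connell \cite{EO} and Engl\"ander and Pinsky \cite{EP} for quadratic branching, and to Duquesne and Winkel \cite{DW} for continuous-state branching processes. Berestycki, Kyprianou and Murillo-Salas \cite{BKM} gave it a pathwise form for a superprocess $X$ with a general supercritical branching mechanism $\psi$. They showed that $X$ is a branching particle system $Z$, made of the prolific individuals, dressed with subcritical mass. The construction is driven by the positive root $\lambda^*$ of $\psi$, through the martingale $\exp\{-\lambda^*\|X_t\|\}$, and $Z_t$ is a Poisson sample of $\lambda^*X_t$.

It was later understood \cite{KPR,EKW} that $\lambda^*$ may be replaced by a \emph{martingale function}, that is, a function $w$ for which $\exp\{-\langle w,X_t\rangle\}$ is a martingale. The resulting backbone is a Poisson sample of $wX_t$. To ask which backbones a superprocess has is therefore to ask for its martingale functions. Suppose that the motion is Brownian and allow $w$ to depend on time. After scaling and time reversal, the bounded martingale functions are then the \emph{entire solutions} of the Fisher--KPP equation
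\begin{equation}\label{kpp}
\partial_t u=\tfrac12\Delta u+f(u),\qquad 0\le u\le 1,\qquad (t,x)\in\R\times\R^d,
\end{equation}
with $f=-\psi$ and $f'(0)=1$. The best known of these are the planar fronts, which exist for every speed $c\geq\sqrt2$. Their probabilistic study began with McKean \cite{McK} and Lalley and Sellke \cite{LS}, and was carried over to superprocesses, by means of the prolific backbone, in \cite{KLMR}.

The description of all entire solutions of (\ref{kpp}) was taken up by Hamel and Nadirashvili \cite{HN1,HN2}. For concave $f$ of class $C^2$ they built an infinite-dimensional family of solutions by mixing planar fronts, of which only finitely many may have the minimal speed. They proved that this family contains every solution for which
\begin{equation}\label{HNcond}
\lim_{t\to-\infty}\ \sup_{|x|\le c|t|}u(t,x)=0\qquad\text{for some }c>\sqrt2,
\end{equation}
and they conjectured that it is dense among all entire solutions. The solutions satisfying (\ref{HNcond}) have since been studied in depth; see Hamel and Rossi \cite{HR} and Alwan et al.\ \cite{AHLTZ}. This condition, however, excludes what happens at or near the minimal speed, where the solution cannot be read off from the linearised equation in the whole space. We are not aware of a classification without it in any dimension.

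In this paper we give the complete classification. We show that for every entire solution $u\not\equiv1$ the measures
\[
\Big(1-\frac{|p|^2}2\Big)\Big(\frac t{2\pi}\Big)^{d/2}e^{t(1-|p|^2/2)}\,u(-t,tp)\,\dd p,\qquad |p|\le\sqrt2,
\]
converge as $t\to\infty$. The limit, which we call the \emph{trace} of $u$, determines $u$, and every finite measure on the closed ball is a trace. Point masses correspond to planar fronts, and the boundary sphere corresponds to the minimal speed. Concavity of $f$ is not needed. The conjecture of Hamel and Nadirashvili follows, as do the classification of all non-planar travelling waves and the fact that every entire solution satisfies $\partial_tu\geq\sqrt2\,|\nabla u|$. For super-Brownian motion we deduce that the limit of $\langle w(t,\cdot),X_t\rangle$ is a linear function of the trace. This limit is finite for every bounded martingale function except the constant $\lambda^*$.

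Several ideas in the proof come from elsewhere. Widder \cite{Wid} used time inversion, in the form of the Appell transform, to represent positive ancient solutions of the heat equation. Replacing the KPP nonlinearity by a moving absorbing boundary is the method of Bramson \cite{Bra}, G\"artner \cite{Gar} and Hamel et al.\ \cite{HNRR}. Initial traces with a part on the boundary of the domain appear in Dahlberg and Kenig \cite{DK}. Classifying the solutions of a superprocess equation by a trace is the programme of Dynkin, Kuznetsov, Le Gall, Marcus and V\'eron; see \cite{Dyn,Mse}. The observation that joins these ideas is that, after inversion, (\ref{kpp}) becomes a heat equation whose absorption is negligible inside a fixed ball and overwhelming outside it. The layer between the two regimes is much thinner than the diffusive scale.

The paper is organised as follows. Section \ref{prelim} fixes the assumptions and recalls the known results that we use. Section \ref{results} begins with the key analytical statement, which concerns the trace. From it we derive the classification of entire solutions, and then that of martingale functions. Section \ref{proofs} contains the proof of the analytical statement.

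\section{Preliminaries}\label{prelim}

We write $\langle h,\nu\rangle=\int h\,\dd\nu$ and $\|\nu\|=\langle1,\nu\rangle$. Standard Brownian motion in $\R^d$, $d\geq1$, is denoted by $\xi$, its semigroup by $\cP_t$ and its transition density by $G_t$. For a function $u$ of time and space, $u(t)$ stands for $u(t,\cdot)$.

\subsection{The Fisher--KPP equation}

Throughout the paper we assume that $f\in C^1([0,1])$ satisfies
\begin{equation}\label{F1}
f(0)=f(1)=0,\qquad f>0\text{ on }(0,1),\qquad f'\le f'(0)=1,
\end{equation}
and that, for some $\varepsilon>0$ and $C<\infty$,
\begin{equation}\label{F2}
g(u):=1-\frac{f(u)}{u}\le C\Big(1+\log\frac1u\Big)^{-2-\varepsilon},\qquad 0<u\le1.
\end{equation}
We set $g(0)=0$, and note that $0\le g\le1$. The conditions (\ref{F1}) are those of Kolmogorov, Petrovskii and Piskunov \cite{KPP}, with $f'(0)$ scaled to $1$. Condition (\ref{F2}) holds whenever $f'$ is H\"older continuous at $0$. In particular the setting of \cite{HN2} is covered.

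Let $S_t$ be the semigroup which solves the Cauchy problem for (\ref{kpp}). By parabolic regularity, the set of entire solutions is compact for locally uniform convergence. By the strong maximum principle, an entire solution which takes the value $1$ is identically $1$. We write
\[
\cE=\{u:\ u\text{ is an entire solution of (\ref{kpp}) and }u\not\equiv1\}
\]
and give $\cE$ the topology of locally uniform convergence.

We use two classical results, for which see \cite{KPP,AW}. The first is the hair-trigger effect: if $h$ is continuous, $0\le h\le1$ and $h\not\equiv0$, then $S_th\to1$ locally uniformly. The second is the existence of planar fronts of every speed $c\geq\sqrt2$, which we index as follows. Put
\[
R=\sqrt2,\qquad B=\{p\in\R^d:|p|\le R\},\qquad\omega(p)=1-\frac{|p|^2}{2},
\]
and let
\[
e_p(t,x)=\exp\{p\cdot x+(1+|p|^2/2)t\},
\]
which solves the linear equation $\partial_te_p=\frac12\Delta e_p+e_p$. For each $p\in B$ there is an entire solution of the form $U(p\cdot x+(1+|p|^2/2)t)$, where $U$ increases from $0$ to $1$. We call it a \emph{front with exponent $p$}. If $p\neq0$ its speed is $1/|p|+|p|/2$. If $p=0$ it does not depend on $x$.

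\subsection{Super-Brownian motion and its prolific backbone}\label{sbm}

Let $X$ be a super-Brownian motion whose branching mechanism $\psi$ is supercritical, has finite mean and satisfies $\psi(\infty)=\infty$. By scaling time, space and mass we may suppose that $\psi'(0+)=-1$ and $\lambda^*=1$. Thus
\[
\psi(\lambda)=-\lambda+\beta\lambda^2+\int_{(0,\infty)}(e^{-\lambda x}-1+\lambda x)\,\Pi(\dd x),\qquad\psi(1)=0,
\]
where $\beta\geq0$ and $\int(x\wedge x^2)\Pi(\dd x)<\infty$. We assume that
\begin{equation}\label{moment}
\int_1^\infty x(\log x)^{2+\varepsilon}\,\Pi(\dd x)<\infty\qquad\text{for some }\varepsilon>0.
\end{equation}
Then $f=-\psi$ satisfies (\ref{F1}), by convexity of $\psi$. It also satisfies (\ref{F2}), as one sees by splitting the integral at $x=u^{-1/2}$ in the bound $g(u)\le\beta u+\int x(1\wedge ux)\Pi(\dd x)$.

Let $\mathbb P_\nu$ be the law of the c\`adl\`ag version of $X$ issued from a finite, compactly supported measure $\nu$. For this $f$, the semigroup $S_t$ acts on all bounded measurable $h\geq0$, and
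\begin{equation}\label{laplace}
\mathbb E_\nu\big(e^{-\langle h,X_t\rangle}\big)=e^{-\langle S_th,\nu\rangle}.
\end{equation}
Theorem 2 of \cite{BKM} and its proof construct $X$ together with its prolific backbone $Z$. The latter is a branching Brownian motion with branching generator $s\mapsto\psi(1-s)$. Given $X_t$, the measure $Z_t$ is a Poisson random measure with intensity $X_t$.

\subsection{Martingale functions}\label{mf}

\begin{definition}\rm
A \emph{martingale function} is a bounded measurable $w:[0,\infty)\times\R^d\to[0,\infty)$ such that $\exp\{-\langle w(r+t),X_t\rangle\}$, $t\geq0$, is a $\mathbb P_\nu$-martingale for all $r\geq0$ and all $\nu$.
\end{definition}

By (\ref{laplace}) this means that $w(r)=S_tw(r+t)$ for all $r,t\geq0$. Since $S_t\lambda\to1$ for every constant $\lambda>0$, it follows that $w\le1$. Hence $w(t)=u(-t)$ for a unique entire solution $u$ of (\ref{kpp}). Conversely, every entire solution gives a martingale function in this way.

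\section{Entire solutions and backbones}\label{results}

\subsection{The trace of an entire solution}

For a non-negative function $u$ on $\R\times\R^d$ and $t>0$, define a measure on $B$ by
\begin{equation}\label{tracedef}
\mu^u_t(\dd p)=\omega(p)\Big(\frac t{2\pi}\Big)^{d/2}e^{t\omega(p)}\,u(-t,tp)\,\dd p.
\end{equation}
For example, $\mu_t^{e_p}(\dd y)=\omega(y)G_{1/t}(y-p)\,\dd y$, which converges to $\omega(p)\delta_p$. Let $\mathcal M(B)$ be the space of finite non-negative measures on the closed ball $B$, with the topology of weak convergence. The next theorem contains the analytical work of the paper, and is proved in Section \ref{proofs}.

\begin{theorem}\label{trace}
For every $u\in\cE$, the measures $\mu_t^u$ converge in $\mathcal M(B)$ as $t\to\infty$. The limit $\mu^u$ has the following properties.
\begin{itemize}
\item[(i)] The map $u\mapsto\mu^u$ is continuous on $\cE$.
\item[(ii)] The trace of $u(\cdot+\tau,\cdot+z)$ is $e_p(\tau,z)\,\mu^u(\dd p)$.
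\item[(iii)] For $u,\tilde u\in\cE$, we have $u\le\tilde u$ if and only if $\mu^u\le\mu^{\tilde u}$. Moreover, if $\mu^u=m\,\omega(p)\delta_p$ with $|p|<R$, then $u\le m\,e_p$.
\item[(iv)] Suppose that $\mu^u=\sum_{i=1}^nm_i\mu^{u_i}$, where $u_i\in\cE$ and $m_i\geq0$. Let $h_t$ be either $1\wedge|u(-t)-\sum_im_iu_i(-t)|$ or $u(-t)^2$. Then $S_th_t\to0$ locally uniformly as $t\to\infty$.
\end{itemize}
\end{theorem}

\subsection{Classification of entire solutions}

We can now state and prove our main result.

\begin{theorem}\label{main}
Assume (\ref{F1}) and (\ref{F2}). In every dimension, the map $u\mapsto\mu^u$ is a homeomorphism from $\cE$ onto $\mathcal M(B)$, and both it and its inverse preserve order. The solutions whose trace is a positive multiple of $\delta_p$ are the translates of the front with exponent $p$.
\end{theorem}

\begin{proof}
By Theorem \ref{trace}, the map is continuous and injective, and the statement about order holds. In particular, only the zero solution has trace zero.

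\medskip\noindent\emph{Point masses.} Let $u$ be a front with exponent $p$. It is invariant under every translation $(\tau,z)$ with $e_p(\tau,z)=1$. By Theorem \ref{trace}(ii), each $q$ in the support of $\mu^u$ satisfies $e_q(\tau,z)=1$ for all these translations. Hence $(q,1+|q|^2/2)=\alpha\,(p,1+|p|^2/2)$ for some real $\alpha$, which forces $\alpha=1$ or $\alpha=2/|p|^2$. As $q\in B$, we get $q=p$. So $\mu^u$ is a positive multiple of $\delta_p$, and by translating $u$ in time we obtain every positive multiple.

\medskip\noindent\emph{Finite sums.} Take distinct points $p_1,\dots,p_n$ in the interior of $B$, and $m_1,\dots,m_n>0$. Let $u_i$ be the front with trace $m_i\omega(p_i)\delta_{p_i}$. The function $\underline u=\max_iu_i$ is a subsolution of (\ref{kpp}). Since $f(u)\le u$, the function $\overline u=1\wedge\sum_im_ie_{p_i}$ is a supersolution. By Theorem \ref{trace}(iii), $\underline u\le\overline u$. As $T\to\infty$, the functions $S_{t+T}\,\underline u(-T)$ therefore increase to an entire solution $u$ with $\underline u\le u\le\overline u$, and $u\in\cE$. From (\ref{tracedef}),
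\[
m_j\omega(p_j)\delta_{p_j}\le\mu^u\le\sum_im_i\omega(p_i)\delta_{p_i}\qquad\text{for each }j.
\]
The $p_i$ are distinct, so the second inequality is an equality. Thus the set of traces is dense in $\mathcal M(B)$.

\medskip\noindent\emph{Compactness.} Let $u_n\in\cE$ have traces of bounded mass. We claim that $\sup_nu_n(0,0)<1$. If not, we may assume that $u_n(0,0)\to1$ and $u_n(0,0)>1/2$. Each $u_n(-t,0)$ tends to $0$ as $t\to\infty$, by Lemma \ref{apriori} below. So there are $\tau_n>0$ with $u_n(-\tau_n,0)=1/2$. Along a subsequence, $u_n(\cdot-\tau_n,\cdot)$ converges to some $u\in\cE$ with $u(0,0)=1/2$. As $u<1$ everywhere, we must have $\tau_n\to\infty$. By Theorem \ref{trace}(i) and (ii),
\[
\|\mu^u\|\le\liminf_n e^{-\tau_n}\|\mu^{u_n}\|=0.
\]
Hence $u\equiv0$, which is a contradiction. The claim follows.

Now suppose that $\mu^{u_n}\to\mu$ in $\mathcal M(B)$. By the claim, the sequence $(u_n)$ is relatively compact in $\cE$. Every limit point has trace $\mu$, so $(u_n)$ converges. This shows that the set of traces is closed, and hence equal to $\mathcal M(B)$. It also shows that the inverse map is continuous.
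\end{proof}

From now on, $u_\mu$ denotes the solution with trace $\mu$.

\begin{corollary}\label{cor}
Assume (\ref{F1}) and (\ref{F2}).
\begin{itemize}
\item[(a)] Every $u\in\cE$ is a locally uniform limit of solutions whose traces are finitely supported in $\{0<|p|<R\}$.
\item[(b)] Every entire solution satisfies $\partial_tu\geq\sqrt2\,|\nabla u|$. If it is not constant, then $\partial_tu>0$ everywhere.
\item[(c)] For $c\in\R^d$, the solution $u_\mu$ is a function of $x-ct$ if and only if $\mu$ is carried by $\{p\in B:|p+c|^2=|c|^2-2\}$.
\item[(d)] The solution $u_\mu$ is radial in $x$ if and only if $\mu$ is invariant under the orthogonal group.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) holds because such measures are dense in $\mathcal M(B)$. For (b), let $|z|\le\sqrt2\,\tau$. Then $\log e_p(\tau,z)\geq\tau(1-|p|/\sqrt2)^2\geq0$ for every $p$. So $u(t+\tau,x+z)\geq u(t,x)$ by Theorem \ref{trace}(ii) and (iii), which gives the inequality. If $\partial_tu$ vanishes at some point, then by the strong maximum principle it vanishes at all earlier times, and so at all times. For $u\in\cE$, Theorem \ref{trace}(ii) then gives $\mu^u=0$. Part (c) follows from the same formula with $z=c\tau$, together with injectivity. Part (d) follows from (\ref{tracedef}) and injectivity.
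\end{proof}

\begin{remark}\rm
For concave $f$, the solution which Hamel and Nadirashvili \cite{HN2} attach to finitely many distinct fronts lies between their maximum and their sum. By (\ref{tracedef}), its trace is the sum of the corresponding point masses. Corollary \ref{cor}(a) therefore proves their conjecture. Theorem \ref{main} also describes the closure of their family. The trace may have an arbitrary finite part on the sphere $|p|=R$. Inside the ball, the amplitude $\mu(\dd p)/\omega(p)$ of the linear modes $e_p$ may have infinite mass.
\end{remark}

\subsection{Classification of martingale functions}

We return to the super-Brownian motion of Section \ref{sbm}, so that $f=-\psi$. For $p\in B$, put
\[
W_p=\limsup_{n\to\infty}\,\langle u_{\delta_p}(-n),X_n\rangle .
\]
By Theorem \ref{main}, $u_{\delta_p}(t,x)$ is jointly continuous in $(p,t,x)$, so $W_p$ is jointly measurable in $p$ and $X$. The next result says that the nonlinear superposition of fronts is linear at the level of the superprocess.

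\begin{theorem}\label{prob}
Assume (\ref{moment}). The martingale functions of $X$ are the constant $1$ and the functions $w(t,x)=u_\mu(-t,x)$, $\mu\in\mathcal M(B)$. For every $\mu\in\mathcal M(B)$ and every finite, compactly supported $\nu$,
\begin{equation}\label{limit}
\lim_{t\to\infty}\langle u_\mu(-t),X_t\rangle=\int_BW_p\,\mu(\dd p)<\infty\qquad\mathbb P_\nu\text{-almost surely.}
\end{equation}
The sums $\langle u_\mu(-t),Z_t\rangle$ over the prolific backbone converge in probability to the same limit. Moreover,
\begin{equation}\label{formula}
u_\mu(t,x)=-\log\mathbb E_{\delta_0}\Big(\exp\Big\{-\int_Be_p(t,x)\,W_p\,\mu(\dd p)\Big\}\Big).
\end{equation}
\end{theorem}

\begin{proof}
The first sentence follows from Theorem \ref{main} and Section \ref{mf}. By the convergence of bounded martingales, $\langle u_\mu(-t),X_t\rangle$ has an almost sure limit $L(\mu)\in[0,\infty]$, and
\begin{equation}\label{Llaplace}
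\mathbb E_\nu\big(e^{-L(\mu)}\big)=e^{-\langle u_\mu(0),\nu\rangle}.
\end{equation}
By (\ref{laplace}), each of the functions $h_t$ in Theorem \ref{trace}(iv) satisfies $\langle h_t,X_t\rangle\to0$ in probability. Since $|u-\sum_im_iu_i|(-t)$ is at most a constant multiple of the first of them, we obtain
\begin{equation}\label{linear}
L\Big(\sum_im_i\mu_i\Big)=\sum_im_iL(\mu_i)\qquad\text{almost surely}
\end{equation}
for all finite families of $m_i>0$ and $\mu_i\in\mathcal M(B)$. In particular, as $m\downarrow0$,
\[
\mathbb E_\nu\big(e^{-mL(\mu)}\big)=e^{-\langle u_{m\mu}(0),\nu\rangle}\to1,
\]
so $L(\mu)$ is almost surely finite. Next, if $\mu_n\to\mu$, then (\ref{Llaplace}), (\ref{linear}) and Theorem \ref{main} give
\[
\mathbb E_\nu\big[(e^{-L(\mu_n)}-e^{-L(\mu)})^2\big]
=\mathbb E_\nu\big[e^{-L(2\mu_n)}-2e^{-L(\mu_n+\mu)}+e^{-L(2\mu)}\big]\to0.
\]
Thus $L(\mu_n)\to L(\mu)$ in probability.

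Fix $\mu\neq0$. Let $p_1,p_2,\dots$ be independent samples from $\mu/\|\mu\|$, independent of $X$, and put $\mu_n=n^{-1}\|\mu\|\sum_{i\le n}\delta_{p_i}$. We use the strong law of large numbers for non-negative variables, whose mean may be infinite, and then Fubini's theorem. They show that, for almost every sequence $(p_i)$, we have $\mu_n\to\mu$ and
\[
L(\mu_n)=\frac{\|\mu\|}n\sum_{i\le n}W_{p_i}\longrightarrow\int_BW_p\,\mu(\dd p)\qquad\mathbb P_\nu\text{-almost surely.}
\]
This proves (\ref{limit}). Formula (\ref{formula}) follows from (\ref{Llaplace}) with $\nu=\delta_0$ and Theorem \ref{trace}(ii).

Finally, given $X_t$, the variable $\langle u_\mu(-t),Z_t\rangle$ has mean $\langle u_\mu(-t),X_t\rangle$ and variance $\langle u_\mu(-t)^2,X_t\rangle$. We have seen that this variance tends to $0$ in probability, so the statement about $Z$ follows from Chebyshev's inequality.
\end{proof}

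\begin{remark}\rm
Theorem \ref{prob} singles out the prolific backbone in two ways. First, $\langle w(t),X_t\rangle$ is the conditional mean size of a Poisson sample of $w(t)X_t$. It has a finite limit for every martingale function except $w\equiv1$. Secondly, suppose that under every $\mathbb P_\nu$ the martingale $\exp\{-\langle w(t),X_t\rangle\}$ is the conditional probability of an event. For $w\equiv1$ this is the case, the event being $\{\|X_t\|\to0\}$. The limit of $\langle w(t),X_t\rangle$ is then $0$ or $\infty$, so either $w\equiv1$ or $w\equiv0$. No other behaviour of the population, however fine and however dependent on direction, defines a martingale function in this way.
\end{remark}

\begin{remark}\rm
Up to positive constants, $W_p$ is the limit of the additive martingale $\langle e_p(-t),X_t\rangle$ when $|p|<R$, and of the derivative martingale in the direction $p$ when $|p|=R$; see \cite{KLMR}. We have not used this. The proof above shows that $p\mapsto W_p$ is continuous in probability on the closed ball. For related results on particle systems, see Madaule \cite{Mad} for the passage to the critical parameter in one dimension, and Stasi\'nski et al.\ \cite{SBM} for integrals of derivative martingales over directions.
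\end{remark}

\section{Proof of Theorem \ref{trace}}\label{proofs}

Fix $\eta\in(0,1)$ and consider solutions $u\in\cE$ with $u(0,0)\le1-\eta$. Every $u\in\cE$ satisfies this for some $\eta$. Unless we say otherwise, the positive constants $c$ and $C$ depend only on $d$, $f$ and $\eta$, and may change from line to line. We start from a rough pointwise bound, whose proof is given in Section \ref{aprioriproof}.

\begin{lemma}\label{apriori}
For all $t\geq1$ and $x\in\R^d$,
\[
u(-t,x)\le Ct^{C}\exp\Big\{-t+\frac{|x|^2}{2t}\Big\}.
\]
\end{lemma}

For $s>0$ and $y\in\R^d$, define
\[
\Gamma(s,y)=(2\pi s)^{-d/2}e^{\omega(y)/s},\qquad v(s,y)=\Gamma(s,y)\,u(-1/s,\,y/s).
\]
We call $v$ the \emph{inversion} of $u$. It is the Appell transform of $e^{-t}u(t,x)$, and direct differentiation gives
\begin{equation}\label{veq}
\partial_sv=\tfrac12\Delta v-s^{-2}g\big(u(-1/s,y/s)\big)\,v.
\end{equation}
The inversion of $e_p$ is $G_s(y-p)$. In these variables $\mu^u_{1/s}(\dd y)=\omega(y)v(s,y)\,\dd y$ on $B$, and Lemma \ref{apriori} states that
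\begin{equation}\label{vrough}
v(s,y)\le Cs^{-C},\qquad 0<s\le1,\quad y\in\R^d.
\end{equation}

We shall compare $v$ with solutions of the heat equation in balls slightly larger and slightly smaller than $B$. Let $\cP^r_s$ be the semigroup of Brownian motion killed on leaving $B_r=\{|y|<r\}$. It is symmetric and increases with $r$. Let $\phi_r$ be its principal eigenfunction, with $\phi_r(0)=1$ and $\phi_r=0$ outside $B_r$. Then $\phi_r(y)=\phi_1(y/r)$, and $\phi_1$ is Lipschitz, radially decreasing and comparable to $(1-|y|)^+$. For $R-1\le r\le r'\le R+1$ and $s>0$ it follows that
\begin{equation}\label{ball}
0\le\phi_{r'}-\phi_r\le C(r'-r),\qquad
e^{-Cs}\phi_r\le\cP^r_s\phi_r\le\phi_r,\qquad
\cP^r_s1\le Cs^{-1/2}\phi_r.
\end{equation}
The last bound is obtained by enclosing the ball in a tangent half-space.

Fix $\kappa$ with $1/(2+\varepsilon)<\kappa<1/2$, and put
\[
a_s=s^{1-\kappa},\qquad\theta=\min\{\tfrac12-\kappa,\ \kappa(2+\varepsilon)-1\}>0.
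\]
The quantity $a_s$ is the width of our boundary layer. Note that $a_s/\sqrt s\le s^\theta$ for $s\le1$. For functions $h(y)$ and $V(s,y)$, and $s\le1$, we write
\[
\|h\|_\phi=\int|h|\,\phi_R\,\dd y,\qquad[V]_s=\int|V(s,y)|\,\phi_{R+a_s}(y)\,\dd y .
\]

Call a continuous function $V$ on $[s_0,\infty)\times\R^d$ \emph{admissible} if $0\le V\le\Gamma$ and, for every $s>s_0$ and every starting point of $\xi$, the process $V(s-r,\xi_r)$, $0\le r\le s-s_0$, is a submartingale. We need three examples.
\begin{itemize}
\item By (\ref{veq}), the inversion of any continuous $[0,1]$-valued solution of the equation in (\ref{kpp}) on $[-1/s_0,\infty)\times\R^d$ is admissible.
\item For $m\geq0$, the function $(v-mG_s(\cdot-p))^+$ is admissible, because $G_s(\cdot-p)$ solves the heat equation.
\item If $\tilde v$ is the inversion of another solution $\tilde u$, then $(v-\tilde v)^+$ is admissible. Indeed, $u-f(u)$ is non-decreasing and Lipschitz by (\ref{F1}). So $v-\tilde v$ solves a heat equation with a non-negative killing rate, which is bounded for $s\geq s_0$. The claim then follows from the Feynman--Kac formula.
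\end{itemize}

The first step is a stability estimate. It shows that the weighted norm $[V]_s$ controls the total mass at later times, although the weight is small near the boundary.

\begin{lemma}\label{stab}
Let $V$ be admissible on $[s_0,\infty)$, and let $s_0\le s\le1$. There is a function $E_s\geq0$ with $\int E_s\,\dd y\le Cs$ such that
\begin{equation}\label{upper}
V(s')\le\cP^{R+a_s}_{s'-s}V(s)+E_s\qquad\text{for }s\le s'\le2s.
\end{equation}
Moreover,
\begin{equation}\label{stabineq}
\int V(s',y)\,\dd y\le Cs^{-1/2}\big([V]_{s_0}+s\big)\qquad\text{for all }s'\geq2s.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
E_s(y)=s^{-d/2}\exp\Big\{-\frac{(|y|\vee(R+a_s))^2-2}{4s}\Big\}.
\]
Since $a_s/s=s^{-\kappa}$, we have $\int E_s\le Cs$. At times in $[s,2s]$, we have $V\le\Gamma\le E_s$ outside $B_{R+a_s}$. Also, $E_s$ is constant on the closure of this ball. So (\ref{upper}) follows by stopping the submartingale when $\xi$ leaves the ball.

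Integrate (\ref{upper}), and use the symmetry of the semigroup and the last bound in (\ref{ball}). This gives
\begin{equation}\label{mass}
\int V(2s,y)\,\dd y\le Cs^{-1/2}[V]_s+Cs.
\end{equation}
If $2s\le1$, then (\ref{ball}), (\ref{upper}) and (\ref{mass}) also give
\[
[V]_{2s}\le\int V(2s)\,\phi_{R+a_s}\,\dd y+Ca_s\int V(2s)\,\dd y\le(1+Cs^\theta)[V]_s+Cs.
\]
We iterate this along $s_0,2s_0,4s_0,\dots$. The product of the factors is bounded, so $[V]_\sigma\le C([V]_{s_0}+\sigma)$ whenever $\sigma=2^js_0\le1$. Choose such a $\sigma$ in $(s/2,s]$ and apply (\ref{mass}) at time $\sigma$. This proves (\ref{stabineq}), because $V(s')\le\cP_{s'-2\sigma}V(2\sigma)$ for $s'\geq2\sigma$.
\end{proof}

The second step improves the rough bound (\ref{vrough}) to a sharp bound in the mean. Write $N(s)=\int v(s,y)\,\dd y$.

\begin{lemma}\label{bounded}
For $s\le s'\le2s\le1$,
\begin{equation}\label{lower}
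v(s')\geq e^{-Cs^\theta}\,\cP^{R-a_s}_{s'-s}v(s).
\end{equation}
Moreover, $[v]_s\le C$ and $N(s)\le Cs^{-1/2}$ for all $s\le1$.
\end{lemma}

\begin{proof}
Let $r\in[s,2s]$ and $|y|\le R-a_s$. Then $\omega(y)\geq ca_s$, so (\ref{vrough}) gives
\begin{equation}\label{usmall}
u(-1/r,y/r)=\frac{v(r,y)}{\Gamma(r,y)}\le Cs^{-C}e^{-cs^{-\kappa}}.
\end{equation}
By (\ref{F2}), the killing rate in (\ref{veq}) is at most $Cs^{-2+\kappa(2+\varepsilon)}\le Cs^{\theta-1}$ in this region. The Feynman--Kac formula, restricted to paths which stay in $B_{R-a_s}$, now gives (\ref{lower}).

Put $I(s)=1+[v]_s$. By (\ref{mass}),
\begin{equation}\label{NI}
N(s)\le Cs^{-1/2}I(s/2),\qquad s\le1.
\end{equation}
For $s\le1/2$, we use (\ref{ball}), and then (\ref{lower}) and (\ref{NI}), to get
\[
[v]_s\le\int v(s)\,\phi_{R-a_s}\,\dd y+Ca_sN(s)\le e^{Cs^\theta}[v]_{2s}+Cs^\theta I(s/2).
\]
Hence, with $\delta(s)=Cs^\theta$,
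\begin{equation}\label{threeterm}
I(s)\le(1+\delta(s))\,I(2s)+\delta(s)\,I(s/2).
\end{equation}

By (\ref{vrough}) there is $b\geq1$ with $I(s)\le Cs^{-b}$. Let $A=2^{b+1}\geq4$, and choose $s_1\le1/2$ with $\delta(s_1)\le1/(2A)$. Suppose that $I(s)\geq AI(2s)$ for some $s\le s_1$. Then (\ref{threeterm}) gives $\delta(s)I(s/2)\geq I(s)/2$, so that $I(s/2)\geq AI(s)$. By induction $I(2^{-j}s)\geq A^j$ for all $j$, which contradicts $I(2^{-j}s)\le C2^{jb}s^{-b}$.

We conclude that $I(s/2)\le AI(s)$ for all $s\le s_1$. Inserting this in (\ref{threeterm}) gives
\[
I(s)\le\frac{1+\delta(s)}{1-A\delta(s)}\,I(2s),\qquad s\le s_1.
\]
The product of these factors along a dyadic sequence is bounded, and $I\le C$ on $[s_1,1]$. So $I\le C$ on $(0,1]$. The bound on $N$ follows from (\ref{NI}).
\end{proof}

The third step shows that $v$ is asymptotic to a solution of the heat equation in $B$ with zero boundary values. Let $q_s(y,p)$ be the transition density of $\cP^R_s$. It is smooth up to the boundary and vanishes there. Since $\nabla\omega\neq0$ on the boundary, the ratio $q_s(y,p)/\omega(p)$ extends to a continuous non-negative function $k_s(y,p)$ on $(0,\infty)\times B\times B$. For $\mu\in\mathcal M(B)$, put
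\[
K_s\mu(y)=\int_Bk_s(y,p)\,\mu(\dd p).
\]

\begin{lemma}\label{approx}
There is $\mu\in\mathcal M(B)$ with $\|\mu\|\le C$ such that, for $s\le1/2$ and $\zeta\in C^2(B)$,
\begin{align}
|\langle\zeta,\mu^u_{1/s}\rangle-\langle\zeta,\mu\rangle|&\le C\|\zeta\|_{C^2}\,s^\theta,\label{weak}\\
\|v(s)-K_s\mu\|_\phi&\le Cs^\theta.\label{strong}
\end{align}
\end{lemma}

\begin{proof}
Let $s\le s'\le2s\le1$. By (\ref{upper}) and (\ref{lower}), both $v(s')$ and $\cP^R_{s'-s}v(s)$ lie between
\[
\underline v=e^{-Cs^\theta}\cP^{R-a_s}_{s'-s}v(s)\qquad\text{and}\qquad\overline v=\cP^{R+a_s}_{s'-s}v(s)+E_s.
\]
By (\ref{ball}),
\begin{align*}
\int\overline v\,\phi_R&\le\int\overline v\,\phi_{R+a_s}\le[v]_s+Cs,\\
\int\underline v\,\phi_R&\geq\int\underline v\,\phi_{R-a_s}\geq e^{-Cs^\theta}\int v(s)\,\phi_{R-a_s}\geq e^{-Cs^\theta}\big([v]_s-Ca_sN(s)\big).
\end{align*}
Lemma \ref{bounded} therefore gives $\|v(s')-\cP^R_{s'-s}v(s)\|_\phi\le Cs^\theta$. The semigroup $\cP^R$ is a contraction for $\|\cdot\|_\phi$. Summing the errors along $\sigma,2\sigma,4\sigma,\dots,s$, we obtain
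\begin{equation}\label{chain}
\|v(s)-\cP^R_{s-\sigma}v(\sigma)\|_\phi\le Cs^\theta,\qquad0<\sigma<s\le1/2.
\end{equation}

On $B$ the functions $\omega$ and $\phi_R$ are comparable, so Lemma \ref{bounded} gives $\|\mu^u_{1/s}\|\le C$. The function $\zeta\omega$ is of class $C^2$ and vanishes on the boundary of $B$. By It\^o's formula and (\ref{ball}),
\[
|\cP^R_r(\zeta\omega)-\zeta\omega|\le C\|\zeta\|_{C^2}\int_0^r\cP^R_{r'}1\,\dd r'\le C\|\zeta\|_{C^2}\sqrt r\;\omega\qquad\text{on }B.
\]
Combining this with (\ref{chain}) and the symmetry of $\cP^R$, we find that
\[
|\langle\zeta,\mu^u_{1/s}\rangle-\langle\zeta,\mu^u_{1/\sigma}\rangle|\le C\|\zeta\|_{C^2}\,s^\theta .
\]
Hence $\mu^u_{1/\sigma}$ converges weakly, as $\sigma\downarrow0$, to a measure $\mu$ which satisfies (\ref{weak}). Finally, $\cP^R_{s-\sigma}v(\sigma)=K_{s-\sigma}\mu^u_{1/\sigma}$. By continuity of $k$, this converges to $K_s\mu$ uniformly on $B$. So (\ref{strong}) follows from (\ref{chain}).
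\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Lemma \ref{approx} shows that the trace $\mu^u$ exists.

\medskip\noindent(i) Suppose that $u_n\to u$ in $\cE$. For a suitable $\eta$, all of these solutions are at most $1-\eta$ at $(0,0)$. So the bound on the mass of the trace, and the estimate (\ref{weak}), hold for all of them with the same constant. Since $\mu^{u_n}_t\to\mu^u_t$ for each fixed $t$, it follows that $\mu^{u_n}\to\mu^u$.

\medskip\noindent(ii) Let $\zeta$ be smooth on $B$, and let $\chi$ be the function $\zeta\omega$ extended by zero to $\R^d$. Then $\chi$ is Lipschitz with compact support, and
\[
\langle\zeta,\mu^u_t\rangle=\int\chi(x/t)\,e^tG_t(x)\,u(-t,x)\,\dd x.
\]
If $\tilde u=u(\cdot+\tau,\cdot+z)$, a change of variables gives
\[
\langle\zeta,\mu^{\tilde u}_{t+\tau}\rangle=\int\chi\Big(\frac{x-z}{t+\tau}\Big)e^{t+\tau}G_{t+\tau}(x-z)\,u(-t,x)\,\dd x.
\]
As $t\to\infty$, uniformly for bounded $p=x/t$,
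\[
\chi\Big(\frac{x-z}{t+\tau}\Big)\frac{e^{t+\tau}G_{t+\tau}(x-z)}{e^tG_t(x)}=\chi(p)\,e_p(\tau,z)+O(1/t).
\]
Since $\int e^tG_t(x)u(-t,x)\,\dd x=N(1/t)\le C\sqrt t$, the error term contributes $O(t^{-1/2})$ to the integral. Letting $t\to\infty$ proves (ii).

\medskip\noindent(iii) If $u\le\tilde u$, then $\mu^u\le\mu^{\tilde u}$ by (\ref{tracedef}). Conversely, suppose that $\mu^u\le\mu^{\tilde u}$, and choose $\eta$ to suit both solutions. Let $V=(v-\tilde v)^+$, which is admissible. Since $K_s\mu^u\le K_s\mu^{\tilde u}$, the estimate (\ref{strong}) gives $\|V(s)\|_\phi\le Cs^\theta$. Therefore
\[
[V]_s\le\|V(s)\|_\phi+Ca_sN(s)\le Cs^\theta .
\]
In (\ref{stabineq}), let first $s_0\downarrow0$ and then $s\downarrow0$. This shows that $V(s')=0$ for every $s'>0$. So $u\le\tilde u$ at negative times, and hence at all times by the comparison principle.

If $\mu^u=m\omega(p)\delta_p$ with $|p|<R$, then $K_s\mu^u=mq_s(\cdot,p)\le mG_s(\cdot-p)$. The same argument, applied to $V=(v-mG_s(\cdot-p))^+$, shows that $u\le me_p$.

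\medskip\noindent(iv) Here the constants may also depend on the $u_i$ and $m_i$. Put $s_0=1/t$. Let $V$ be the inversion of the solution which starts from $h_t$ at time $-t$. It is admissible on $[s_0,\infty)$. We claim that $[V]_{s_0}\to0$ as $t\to\infty$.

For the first choice of $h_t$, we have $V(s_0)\le|v(s_0)-\sum_im_iv_i(s_0)|$, where $v_i$ is the inversion of $u_i$. By (\ref{strong}) and the linearity of $K_{s_0}$, we get $\|V(s_0)\|_\phi\le Cs_0^\theta$. The bound on the total masses in Lemma \ref{bounded} then gives $[V]_{s_0}\le Cs_0^\theta$, as in (iii). For the second choice, we split the integral at $|y|=R-a_{s_0}$ and use (\ref{usmall}). This gives
\[
[V]_{s_0}\le Cs_0^{-C}e^{-cs_0^{-\kappa}}[v]_{s_0}+Ca_{s_0}N(s_0),
\]
which tends to $0$ by Lemma \ref{bounded}. The claim is proved.

Now apply (\ref{stabineq}) with $s'=2$, and let first $t\to\infty$ and then $s\downarrow0$. We obtain $\int V(2,y)\,\dd y\to0$. In the original variables, $S_{t-1/2}h_t\to0$ in $L^1_{\rm loc}(\R^d)$. These functions take values in $[0,1]$, so $S_th_t\le e^{1/2}\cP_{1/2}S_{t-1/2}h_t\to0$ locally uniformly.
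\end{proof}

\subsection{Proof of Lemma \ref{apriori}}\label{aprioriproof}

The idea is that a larger value of $u(-t,x)$ would have time to reach the origin and push $u(0,0)$ above $1-\eta$.

We begin with a Harnack inequality. Since $0\le f(u)\le u$, we have $u(t+1)\geq\cP_2u(t-1)$ and $u(t)\le e\,\cP_1u(t-1)$. Also $G_2(z-y)\geq G_1(z-x)G_1(x-y)$ for all $x,y,z$. Hence
\begin{equation}\label{harnack}
u(t+1,z)\geq e^{-1}u(t,x)\,G_1(z-x).
\end{equation}

\medskip\noindent\emph{Decay at the origin.} We show that
\begin{equation}\label{origin}
u(-t,0)\le C_1e^{-t/2},\qquad t\geq0,
\end{equation}
where $C_1$ depends only on $d$, $f$ and $\eta$. We may assume that $u(-t,0)>0$. Choose $r$ so large that the principal Dirichlet eigenvalue of $-\frac12\Delta$ in $B_r$ is at most $1/4$. Choose $u_0\in(0,1)$ with $g\le1/4$ on $[0,u_0]$. By (\ref{harnack}), $u(-t+1)\geq m\phi_r$ with $m=c\,u(-t,0)$. The function $\min(u_0,me^{\tau/2})\phi_r$, $\tau\geq0$, is a subsolution. So $u\geq u_0\phi_r$ at time $-t+1+2\log^+(u_0/m)$.

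By the hair-trigger effect there is $T$, depending only on $d$, $f$ and $\eta$, such that $S_\tau(u_0\phi_r)(0)>1-\eta$ for all $\tau\geq T$. As $u(0,0)\le1-\eta$, we must have $t\le1+2\log^+(u_0/m)+T$. This gives (\ref{origin}).

\medskip\noindent\emph{Transport to the origin.} We show next that there are $c_2,C_2>0$, depending only on $d$ and $f$, such that every entire solution satisfies
\begin{equation}\label{transport}
u(0,0)\geq c_2t^{-C_2}\min\big\{1,\ u(-t,x)\,e^{t\omega(x/t)}\big\},\qquad t\geq2,\quad|x|\le Rt.
\end{equation}
Put $p=-x/t$ and $m=e^{-1}\min\{u(-t,x),e^{-t\omega(p)}\}$. For $1\le\tau\le t$, let $U(\tau)=S_{\tau-1}(mG_1(\cdot-x))$. By (\ref{harnack}), $U(t,0)\le u(0,0)$. By the Feynman--Kac formula,
\begin{equation}\label{FK}
U(t,0)=me^{t-1}G_t(x)\,E\Big[\exp\Big\{-\int_1^tg\big(U(\tau,x+p\tau+b_\tau)\big)\,\dd\tau\Big\}\Big],
\end{equation}
where $b$ is a Brownian bridge of length $t$ from $0$ to $0$. Since $U(\tau,z)\le me^{\tau}G_\tau(z-x)$, we have
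\begin{equation}\label{Ubound}
U(\tau,x+p\tau+b_\tau)\le\exp\{-(t-\tau)\omega(p)-p\cdot b_\tau\}.
\end{equation}

Let $n$ be a unit vector with $p=|p|n$, and let $D$ be the open ball with centre $2n$ and radius $1$. Let $\mathcal A$ be the event that $b_\tau/\sqrt\tau\in D$ and $b_{t-\tau}/\sqrt\tau\in D$ for all $1\le\tau\le t/2$. On $\mathcal A$, for $1\le\tau\le t-1$, we have $p\cdot b_\tau\geq|p|\sqrt{\tau\wedge(t-\tau)}$. Either $|p|\geq1$ or $\omega(p)\geq1/2$, and in both cases (\ref{Ubound}) is at most $\exp\{-\frac12\sqrt{\tau\wedge(t-\tau)}\}$. By (\ref{F2}), the integral in (\ref{FK}) is therefore bounded by a constant on $\mathcal A$.

To estimate $P(\mathcal A)$, let $\rho$ be the density of $\xi_{t/2}$, for $\xi_0=0$, on the event that $\xi_\tau/\sqrt\tau\in D$ for all $1\le\tau\le t/2$. The process $e^{-r/2}\xi_{e^r}$ is a stationary Ornstein--Uhlenbeck process. The probability that it stays in $D$ decays at most exponentially in time, so $\int\rho\geq ct^{-C}$. The function $\rho$ vanishes outside a ball of radius $\sqrt{t/2}$. By the Markov property, time reversal and the Cauchy--Schwarz inequality,
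\[
P(\mathcal A)=\frac1{G_t(0)}\int\rho(y)^2\,\dd y\geq c\Big(\int\rho\Big)^2\geq ct^{-C}.
\]
Since $e^tG_t(x)=(2\pi t)^{-d/2}e^{t\omega(p)}$, the bound (\ref{transport}) now follows from (\ref{FK}).

\medskip\noindent\emph{Conclusion.} It is enough to consider large $t$. Let $\ell=2\log(2C_1t^{C_2}/c_2)$ and $t'=t-\ell$, and suppose that $t$ is so large that $\ell\geq0$ and $t'\geq2$. Apply (\ref{transport}) to $u(\cdot-\ell,\cdot)$ with $t'$ in place of $t$, and bound $u(-\ell,0)$ by (\ref{origin}). For $|x|\le Rt'$ this gives
\[
\min\big\{1,\ u(-t,x)\,e^{t'\omega(x/t')}\big\}\le\tfrac12,
\]
so that $u(-t,x)\le e^{-t'\omega(x/t')}$. For these $x$ we have $t\omega(x/t)-t'\omega(x/t')\le2\ell$. For $|x|>Rt'$ we have $t\omega(x/t)\le2\ell$ and $u\le1$. In both cases $u(-t,x)\le e^{2\ell}e^{-t\omega(x/t)}$, which is the statement of the lemma.\hfill$\square$

\end{document}
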